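\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\N{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\An{{\mathbb A}}
\def\Ek{{\mathcal E}}
\def\Ok{{\mathcal O}}
\def\Dk{{\mathcal D}}
\def\Nk{{\mathcal N}}
\def\Ik{{\mathcal I}}
\def\Dsc{{\mathscr D}}
\def\pb{\boldsymbol{p}}
\def\ex{\mathbf{e}}
\def\tr{{\mathsf T}}
\def\eps{\varepsilon}
\def\lam{\lambda}
\def\om{\omega}
\def\Om{\Omega}
\def\wh{\widehat}
\def\Dh{\dim_{\rm H}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
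\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[A universal exceptional set for Fourier decay]{A universal exceptional set for Fourier decay of self-affine measures, and absolute continuity of typical self-similar measures}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We construct a single set $\Ek\subset\C$ of Hausdorff dimension zero such that an affinely irreducible self-affine measure, in any dimension, has power Fourier decay as soon as the linear part of one of its maps has no eigenvalue in $\Ek$. In particular, an affinely irreducible self-similar measure has power Fourier decay if one of its contraction ratios avoids a fixed set of dimension zero, whatever the rotations, translations and probabilities. This removes the restrictions on the digits and on the dimension from two theorems of Solomyak, and also the assumption of homogeneity. With the same tool we prove that in a real-analytic one-parameter family of linearly irreducible self-similar systems in $\R^d$, the measure is absolutely continuous for all super-critical parameters outside a set of Hausdorff dimension zero. The rotations need not commute, and no spectral gap is assumed.
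\end{abstract}

\maketitle

\section{Introduction and statement of results}

Put $\ex(x)=e^{-2\pi i x}$, and let $\wh\mu(\xi)=\int\ex(\langle\xi,x\rangle)\,d\mu(x)$ be the Fourier transform of a finite measure $\mu$ on $\R^d$. We say that $\mu$ has {\em power Fourier decay}, and write $\mu\in\Dsc_d$, if $|\wh\mu(\xi)|=O(|\xi|^{-\gamma})$ for some $\gamma>0$. This is a quantitative form of the {\em Rajchman property}, which only asks that $\wh\mu$ vanish at infinity. Its many uses are surveyed in \cite{Sahlsten}.

By a {\em self-affine iterated function system} (IFS) we mean a list $\Phi=\{f_j\}_{j=0}^m$ of invertible maps $f_j(x)=A_jx+a_j$ of $\R^d$, all contracting in one norm. Given a probability vector $\pb>0$, the {\em self-affine measure} is the unique probability measure with $\mu=\sum_jp_j\,\mu\circ f_j^{-1}$. The system and the measure are {\em self-similar} if $A_j=r_j\Ok_j$ with $r_j\in(0,1)$ and $\Ok_j$ orthogonal, and {\em homogeneous} if all $A_j$ are equal. The system is {\em affinely irreducible} if its attractor lies in no hyperplane; without this $\mu$ cannot be Rajchman. It is {\em linearly irreducible} if $\{0\}$ and $\R^d$ are the only subspaces invariant under all $A_j$.

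\subsection{Historical background}
The model case is the Bernoulli convolution $\nu_\lam$, defined by $\{\lam x,\lam x+1\}$ with equal weights. It is not Rajchman when $1/\lam\ne2$ is a Pisot number \cite{Erd1}, and it has no power decay when $1/\lam$ is a Salem number (see \cite[Section 5]{PSS}). On the other hand, the argument of Erd\H{o}s \cite{Erd2} and Kahane \cite{Kahane} gives $\nu_\lam\in\Dsc_1$ outside a set of $\lam$ of Hausdorff dimension zero. This was extended to complex $\lam$ by Shmerkin and Solomyak \cite{ShSolb}, and to non-homogeneous systems on the line by Solomyak \cite{Sol21}. In \cite{Sol22} Solomyak treated homogeneous self-affine measures with Lebesgue-almost every real diagonal linear part, and asked about complex eigenvalues and Jordan blocks.

Our starting point is Solomyak's paper \cite{Sol25} on the homogeneous systems $\{\lam\Ok x+a_j\}$ in $\R^d$, with $a_0=0$. It proves power Fourier decay in two situations:
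\begin{enumerate}
\item the digits $a_j$ span $\R^d$, and $\lam$ avoids a set of dimension zero which may depend on $\Ok$ and on the digits;
\item the system is affinely irreducible, $d$ is even, and $\lam\Ok$ avoids a set of measure zero.
\end{enumerate}
Odd $d$ is left open there. All of these arguments need the linear parts to commute.

For non-commuting linear parts, power decay is known under a spectral gap assumption on the rotations (\cite{LV}, \cite[Theorem 4.3]{Sahlsten}), and under irreducibility and proximality assumptions which exclude similitudes \cite{LS}. Slower rates under Diophantine conditions are obtained in \cite{BKS}. The Rajchman property has been characterized by Rapaport \cite{Rap} for self-similar systems and by Feng and Yi \cite{FY} for homogeneous self-affine ones. A Rajchman self-similar measure may still decay very slowly \cite{BB}.

We turn to absolute continuity, which is expected for typical self-similar measures of similarity dimension greater than $d$. For $\nu_\lam$ it was proved almost everywhere by Solomyak \cite{Sol95}, and outside a set of dimension zero by Shmerkin \cite{Shm}. Shmerkin writes the measure as a convolution of a measure of full dimension, supplied by Hochman's theorem \cite{Hoch14}, and a measure with power Fourier decay. His method was extended to other homogeneous families in \cite{ShSol,ShSolb,Sol25}. After a disintegration into random convolutions it also applies to non-homogeneous systems on the line \cite{SSS,KO} and in the plane \cite{SoSp}. Non-commuting rotations leave no such convolution structure. For them, absolute continuity in the whole super-critical region has not, to our knowledge, been established without a transversality condition, which restricts the ratios. Under additional hypotheses on the rotations and the ratios it is proved in \cite{LV,KK}.

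\subsection{Statement of new results}
Call a unit vector $v$ a {\em slow direction} for $\mu$ if there are $\xi_i\to\infty$ with $\xi_i/|\xi_i|\to v$ and $\log|\wh\mu(\xi_i)|/\log|\xi_i|\to0$. By compactness, $\mu\in\Dsc_d$ if and only if there is no slow direction.

\begin{theorem}\label{th:decay}
There is a set $\Ek\subset\C$ with $\Dh\Ek=0$ and the following property. Let $d\ge1$, let $\{A_jx+a_j\}_{j=0}^m$ be an affinely irreducible self-affine IFS in $\R^d$, and let $\pb>0$. If at least one of the matrices $A_j$ has no eigenvalue in $\Ek$, then the self-affine measure $\mu$ belongs to $\Dsc_d$.

More precisely, for every $m$ there is a set $\Ek_m\subset\C^{m+1}$ with $\Dh\Ek_m=0$ such that the following holds for all such systems and all $\pb>0$. If $v$ is a slow direction for $\mu$, and for each $j$ the vector $v$ has a non-zero component in the generalized eigenspace of $A_j^\tr$ for the eigenvalue $z_j$, then $(z_0,\ldots,z_m)\in\Ek_m$.
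\end{theorem}

The first statement follows from the second: take for $\Ek$ the union of all coordinate projections of all $\Ek_m$. Passing to absolute values, which does not raise dimension, we obtain:

\begin{corollary}\label{cor:ss}
There are sets $E\subset(0,1)$ and $E_m\subset(0,1)^{m+1}$ of Hausdorff dimension zero such that every affinely irreducible self-similar measure, in any dimension, has power Fourier decay if one of its contraction ratios lies outside $E$, or if $(r_0,\ldots,r_m)\notin E_m$.
\end{corollary}

\begin{remark}
(a) The corollary contains results (1) and (2) above, settles the case of odd $d$, and for $d=1$ recovers the theorem of \cite{Sol21}. The exceptional sets do not depend on $d$, the rotations, the translations or $\pb$. The statement on slow directions contains the directional form of (2) given in \cite{Sol25}.

(b) Theorem~\ref{th:decay} also covers the homogeneous cases asked about in \cite{Sol22}. The real $d\times d$ matrices with an eigenvalue in $\Ek$ form a set of dimension at most $d^2-1$, because a simple eigenvalue is locally a submersion of the matrix. No smaller bound is possible, as the matrices with eigenvalue $1/3$ show.

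(c) The set $\Ek$ is not explicit, and we do not know whether it can be taken countable. Already for Bernoulli convolutions, countability would imply that Salem numbers do not accumulate at $1$; see \cite[Section 5]{PSS}.
\end{remark}

For the second result let $\Ik$ be an open interval, and let
$$
\Phi_t=\{r_j(t)\Ok_j(t)x+a_j(t)\}_{j=0}^m,\qquad t\in\Ik,
$$
be self-similar systems in $\R^d$ whose ratios, rotations and translations are real-analytic in $t$. Fix $\pb>0$. Let $\om=(\om_1,\om_2,\ldots)$ have independent coordinates of law $\pb$, and let $\Pi_t(\om)$ be the point with address $\om$ for $\Phi_t$. Its law is the self-similar measure $\mu_t$. Write $\Pi_\bullet(\om)$ for the function $t\mapsto\Pi_t(\om)$, and put
$$
\chi(t)=-\sum_jp_j\log r_j(t),\qquad h=I(\om_1;\Pi_\bullet),
$$
where $I$ is mutual information. If $\Pi_\bullet$ determines $\om_1$ almost surely, as it does under the usual non-degeneracy condition of \cite{Hoch14,Hoch}, then $h$ is the entropy $H(\pb)=-\sum p_j\log p_j$.

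\begin{theorem}\label{th:ac}
Outside a set of $t\in\Ik$ of Hausdorff dimension zero, $\mu_t$ is absolutely continuous whenever $\Phi_t$ is linearly irreducible and $h>d\chi(t)$. If $h<d\chi(t)$, then $\mu_t$ is singular.
\end{theorem}

\begin{corollary}\label{cor:ac}
Let $\Ok_0,\ldots,\Ok_m$ be orthogonal matrices acting irreducibly on $\R^d$, let $a_0,\ldots,a_m$ be distinct, and let $\pb>0$. Then the self-similar measure of $\{r_j\Ok_jx+a_j\}$ is absolutely continuous for Lebesgue-almost every $(r_j)\in(0,1)^{m+1}$ with $H(\pb)>-d\sum p_j\log r_j$. On every ray through the origin the exceptions have Hausdorff dimension zero.
\end{corollary}

Indeed, for the ratios $(tr_j)$ we have $\Pi_t(\om)\to a_{\om_1}$ as $t\to0$, so $h=H(\pb)$. The almost everywhere statement follows by Fubini's theorem.

\begin{remark}
(a) In Theorem~\ref{th:ac} the exceptional set can be a dense $G_\delta$, as it is for the projections of the Sierpi\'nski carpet \cite{SV}. So ``Hausdorff dimension zero'' cannot be replaced by ``countable'' or by ``packing dimension zero''. The exceptional set given by our proof depends on $\pb$.

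(b) Linear irreducibility cannot simply be dropped, since excess entropy may be trapped in an invariant subspace; see \cite[Example 1.2]{Hoch}. We treat reducible systems only in the setting of Corollary~\ref{cor:hom} below.

(c) By a theorem of Kittle and Kogler \cite{KK2}, the densities obtained are in $L^q$ for some $q>1$.
\end{remark}

Both theorems rest on Proposition~\ref{prop:count}, a form of the Erd\H{o}s--Kahane argument that uses neither a product formula nor integer sequences. It counts the functions $\langle\xi,\Pi\rangle$ on the symbolic space, for all systems at once. For one fixed measure, bounds on the number of large Fourier coefficients are known from \cite{Tsu15,Khalil,BKS,BY}; what we need is uniformity over the system. The use of a norm that mixes the supremum with a Lipschitz constant is borrowed from Dolgopyat's method \cite{Dolg}.

The proof of Theorem~\ref{th:ac} does not use Hochman's inverse theorem. It exploits the spread of $\partial_t\Pi_t$ on the fibers of $\Pi_t$. The comparison of nearby parameters in Section~\ref{sec:nondeg} is inspired by Wu \cite{Wu}. The almost orthogonality in Sections~\ref{sec:block} and~\ref{sec:rec} is related to Tsujii's transversality argument \cite{Tsu01} and to the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}.

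\subsection{Application: homogeneous self-similar measures}
Homogeneous self-similar systems are linearly reducible when $d\ge3$. For them we combine Corollary~\ref{cor:ss} with Shmerkin's method, as in \cite{Sol25}. Let $\mu(\lam\Ok,\Dk,\pb)$ be the measure defined by $\{\lam\Ok x+a_j\}$, where $\Dk=\{a_j\}$. For a subspace $V$ let $\pi_V$ be the orthogonal projection, and let $H_V(\pb)$ be the entropy of $\sum_jp_j\delta_{\pi_Va_j}$.

\begin{corollary}\label{cor:hom}
Let $d\ge1$, let $\Ok$ be an orthogonal matrix with $d$ distinct eigenvalues, and let $\Dk\subset\R^d$ be finite. For all $\lam\in(0,1)$ outside a set of Hausdorff dimension zero, and all $\pb>0$, the measure $\mu(\lam\Ok,\Dk,\pb)$ is absolutely continuous provided that
\begin{equation}\label{eq:HV}
H_V(\pb)>\dim V\cdot\log(1/\lam)\quad\text{for every $\Ok$-invariant }V\ne\{0\}.
\end{equation}
\end{corollary}

The threshold is sharp: if the opposite strict inequality holds for some $V$, then the projection to $V$ is singular. We use three known results. Here $\Delta_n$ is the least distance between two $n$-fold compositions with different indices.
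\begin{itemize}
\item \cite[Theorem 1.5]{Hoch}: for an affinely irreducible self-similar measure on $\R^d$, either the dimension is the minimum of $d$ and the similarity dimension, or $\Delta_n\to0$ super-exponentially, or almost all conditional measures on the translates of some non-trivial invariant subspace $V_1$ have dimension $\dim V_1$.
\item \cite[Theorem 1.10]{Hoch}: in a real-analytic one-parameter family with $\Pi_\bullet$ injective, $\Delta_n\to0$ super-exponentially only on a set of dimension zero.
\item \cite[Lemma 2.1]{Shm}, in the $d$-dimensional form stated in \cite{Sol25}: if $\Dh\nu=d$ and $\nu'\in\Dsc_d$, then $\nu*\nu'$ is absolutely continuous.
\end{itemize}

\begin{proof}[Proof of Corollary~\ref{cor:hom}]
For all large primes $k$ the eigenvalues of $\Ok^k$ are distinct, so $\Ok^k$ has the same finitely many invariant subspaces as $\Ok$. Separating every $k$-th term of the random series $\sum_n\lam^n\Ok^na_{\om_{n+1}}$, we write the measure as $\mu(\lam^k\Ok^k,\Dk,\pb)*\nu_k$. For an invariant $V\neq\{0\}$, the measure $\pi_V\nu_k$ is self-similar for the maps
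$$
x\mapsto\lam^k\Ok^kx+\sum_{n=1}^{k-1}\lam^n\Ok^nb_n,\qquad b_1,\ldots,b_{k-1}\in\pi_V\Dk,
$$
with similarity dimension $(1-1/k)H_V(\pb)/\log(1/\lam)$. Distinct addresses give distinct power series in $\lam$. Discard the $\lam$ for which $\lam^k\in E$ for some $k$, or for which $\Delta_n\to0$ super-exponentially for some $k$ and $V$. These form a set of dimension zero.

Assume \eqref{eq:HV}, and take $k$ so large that each similarity dimension above exceeds $\dim V$. Since $H_V(\pb)>0$ for all $V$, all the systems involved are affinely irreducible. Hence $\mu(\lam^k\Ok^k,\Dk,\pb)\in\Dsc_d$. We claim that $\Dh\pi_V\nu_k=\dim V$, by induction on $\dim V$. In the first of Hochman's alternatives this is immediate. In the third, the fibers parallel to $V_1$ have full dimension, and so does the projection to $V\cap V_1^\perp$ by induction; the dimension of $\pi_V\nu_k$ is at least the sum of the two. Thus $\Dh\nu_k=d$, and Shmerkin's lemma applies.
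\end{proof}

\section{Preliminary steps of the proof of Fourier decay}

Let $\Om=\{0,\ldots,m\}^\N$, with the shift $\sigma$ and the measure $\PP=\pb^\N$. For a word $u=u_1\ldots u_n$ write $[u]$ for its cylinder, $p_u=\PP[u]$ and $A_u=A_{u_1}\cdots A_{u_n}$. The first $n$ letters of $\om$ are denoted $\om|n$. The coding map $\Pi$ of an IFS satisfies $\Pi(j\om)=A_j\Pi(\om)+a_j$, and
$$
\wh\mu(\xi)=\int\ex(\langle\xi,\Pi\rangle)\,d\PP.
$$
For $g:\Om\to\C$ and $\theta\in(0,1)$ put $g_u(\om)=g(u\om)$ and
$$
\osc g=\sup_{\om,\om'}|g(\om)-g(\om')|,\qquad |g|_\theta=\sup_u\theta^{-|u|}\osc g_u,\qquad\|g\|_\theta=\|g\|_\infty+|g|_\theta.
$$
The empty word is allowed, so $\osc g\le|g|_\theta$. Also $|g_u|_\theta\le\theta^{|u|}|g|_\theta$. For a probability measure $Q$ on $\Om$, let $Q_u$ be the law of $\sigma^{|u|}\om$ conditioned on $[u]$. Words with $Q[u]=0$ are disregarded throughout.

\begin{defi}
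Let $K\ge2$ be an integer. A {\em $(K,\theta)$-family} consists of a pseudo-metric space $X$, maps $T_0,\ldots,T_m:X\to X$, and functions $\phi_x:\Om\to\R$ for $x\in X$, such that:
\begin{enumerate}
\item[(F1)] for every $r>0$, a set of diameter at most $2r$ can be split into $K$ sets of diameter at most $r$;
\item[(F2)] $\dist(x,y)\le K\dist(T_jx,T_jy)$ for all $x,y,j$;
\item[(F3)] $|\phi_x-\phi_y|_\theta\le K\dist(x,y)$ for all $x,y$, and each $\phi_x$ is continuous.
\end{enumerate}
Write $T_u=T_{u_n}\circ\cdots\circ T_{u_1}$. A probability measure $Q$ is {\em compatible} with the family if $(\phi_x)_u-\phi_{T_ux}$ is $Q_u$-almost everywhere constant for all $x$ and $u$. A word $u$ is {\em $\kappa$-regular} for $Q$ if
$$
\Var_{Q_u}(\phi_x-\phi_y)\ge\kappa\dist(x,y)^2\quad\text{for all }x,y\in X.
$$
\end{defi}

\begin{prop}\label{prop:count}
Given $K$ and $\beta>0$, there is $\delta\in(0,1)$ such that for all $\theta\in(0,1)$ and $\kappa>0$ there are $L,N_0\in\N$ and $\eps>0$ with the following property. Consider a $(K,\theta)$-family, a compatible measure $Q$, an integer $N\ge N_0$, a Borel set $G\subset\Om$ and a $1$-separated set $Y\subset X$. Suppose that
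\begin{enumerate}
\item[(i)] for each $\om\in G$, all but at most $\delta N$ of the words $\om|nL$, $0\le n<N$, are $\kappa$-regular;
\item[(ii)] $\diam T_{\om|NL}Y\le1$ for each $\om\in G$;
\item[(iii)] $\bigl|\int_G\ex(\phi_x)\,dQ\bigr|\ge e^{-\eps N}$ for each $x\in Y$.
\end{enumerate}
Then $|Y|\le e^{\beta LN}$.
\end{prop}

We first fix the constants. Let $K_1=4\log K\log_2K$ and $\delta=\min\{1/2,\beta/(8K_1)\}$. Choose $L$ so that
$$
\theta^L\le1/2,\qquad 8\pi K\theta^L\le2\sqrt\kappa,\qquad e^{\beta L/2}\ge4,
$$
and put $r=1/(2K^{L+1})$. By (F1), a set of diameter at most $1$ splits into at most $e^{K_1L}$ sets of diameter at most $r$. Choose $\eta\in(0,1/10)$ with $5\sqrt{\eta/\kappa}\le r$, and define $\eps$ by $e^{3\eps}=(1+\eta^2)^\delta$.

For $x\in X$ and a word $u$, consider the linear functional and its norm
$$
\Lambda_{x,u}(g)=\int g\cdot\bigl(1_G\,\ex(\phi_x)\bigr)_u\,dQ_u,\qquad M_x(u)=\sup_{\|g\|_\theta\le1}|\Lambda_{x,u}(g)|.
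$$
Let $\EE_w$ denote the average over words $w$ of length $L$ with weights $Q_u[w]$. Then
\begin{equation}\label{eq:sub}
\Lambda_{x,u}(g)=\EE_w\Lambda_{x,uw}(g_w),\qquad M_x(u)\le\EE_wM_x(uw),\qquad M_x(u)\le Q(G\,|\,[u]).
\end{equation}
We call $u$ {\em resonant} for $x$ if
$$
\EE_w\bigl(M_x(uw)-M_x(u)\bigr)^2<\eta^2M_x(u)^2.
$$
Resonance takes the place of closeness to an integer in the classical argument. The next two lemmas say that it is frequent and that it is rigid.

\begin{lemma}\label{lem:freq}
For $x\in Y$ let $G_x$ be the set of $\om\in G$ such that all but at most $\delta N$ of the words $\om|nL$, $0\le n<N$, are resonant for $x$. If $N$ is large in terms of $\eps$, then $Q(G_x)\ge2^{-N}$.
\end{lemma}

\begin{lemma}\label{lem:rigid}
Let $u$ be $\kappa$-regular and resonant for both $x$ and $y$. If $\dist(T_ux,T_uy)\le1/(2K)$, then $\dist(T_ux,T_uy)\le r$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
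Fix $\om\in G$ and $J\subset\{0,\ldots,N-1\}$ with $|J|\le2\delta N$, and write $u_n=\om|nL$. Let $Y'$ be the set of $x\in Y$ such that $u_n$ is $\kappa$-regular and resonant for $x$ for every $n\notin J$, $n<N$. For $n=N,N-1,\ldots,0$ we split $Y'$ into pieces whose images under $T_{u_n}$ have diameter at most $r$.

For $n=N$, at most $e^{K_1L}$ pieces are needed, by (ii). If a piece is admissible for $n+1$, then by (F2) its image under $T_{u_n}$ has diameter at most $K^Lr=1/(2K)$. If $n\notin J$, the piece is already admissible for $n$, by Lemma~\ref{lem:rigid}. If $n\in J$, we split it into at most $e^{K_1L}$ parts. For $n=0$ every piece has at most one point, so $|Y'|\le e^{K_1L(1+2\delta N)}$.

There are at most $2^N$ choices of $J$. In view of (i), each $\om\in G$ therefore belongs to at most $2^Ne^{K_1L(1+2\delta N)}$ of the sets $G_x$. Integrating over $\om$ and using Lemma~\ref{lem:freq}, we get
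$$
|Y|\le4^Ne^{K_1L(1+2\delta N)}\le e^{\beta LN}
$$
as soon as $N\ge4K_1/\beta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:freq}]
By \eqref{eq:sub},
$$
\EE_wM_x(uw)^2\ge M_x(u)^2+\EE_w\bigl(M_x(uw)-M_x(u)\bigr)^2.
$$
Let $S_n(\om)$ be the number of $i<n$ for which $\om|iL$ is not resonant. The inequality shows that $M_x(\om|nL)^2(1+\eta^2)^{-S_n}$ is a $Q$-submartingale. Its initial value is at least $e^{-2\eps N}$, by (iii). Since $M_x(u)^2\le Q(G\,|\,[u])$ and $S_N$ depends only on $\om|NL$,
$$
e^{-2\eps N}\le\int_G(1+\eta^2)^{-S_N}\,dQ\le Q(G_x)+e^{-3\eps N}.
$$
For large $N$ this gives $Q(G_x)\ge e^{-3\eps N}\ge2^{-N}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rigid}]
Write $\Lambda,M,\Lambda_w,M_w$ for the functionals and norms attached to $(x,u)$ and $(x,uw)$, and use primes for $y$. By symmetry assume $M'\le M$. Resonance gives $M>0$ and $\EE_wM_w^2\le(1+\eta)^2M^2$.

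We first show that the numbers $\Lambda_w(1)$ are nearly equal. Take $g$ with $\|g\|_\theta=1$ and $|\Lambda(g)|\ge(1-\eta)M$. Since $\|g_w\|_\theta\le1-|g|_\theta/2$, the first identity in \eqref{eq:sub} yields
$$
(1-\eta)M\le(1+\eta)M\bigl(1-|g|_\theta/2\bigr),
$$
so $|g|_\theta\le4\eta$. Thus $g$ is within $8\eta$, in the norm $\|\cdot\|_\theta$, of a constant of modulus at most $1$. It follows that $|\Lambda(1)|\ge(1-9\eta)M$. Put $\zeta=\Lambda(1)/|\Lambda(1)|$ and $z_w=\Lambda_w(1)/M$. Then $|z_w|\le M_w/M$ and $\EE_wz_w=\Lambda(1)/M$, hence
\begin{equation}\label{eq:align}
\EE_w|z_w-\zeta|^2\le(1+\eta)^2-2(1-9\eta)+1\le21\eta.
\end{equation}
The same holds for the quantities $z'_w,\zeta'$ attached to $y$.

Let $\psi=\phi_{T_uy}-\phi_{T_ux}$ and $\Delta=\dist(T_ux,T_uy)$. By compatibility there is $\zeta''$ of modulus one, independent of $w$, with $\Lambda_w'(1)=\zeta''\Lambda_w(\ex(\psi_w))$. By (F3), for every $\om$ the function $\ex(\psi_w)$ is within $4\pi K\theta^L\Delta$ of the constant $\ex(\psi(w\om))$ in the norm $\|\cdot\|_\theta$. Therefore
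$$
\Bigl|\frac{M'}{M}z'_w-\zeta''\ex(\psi(w\om))z_w\Bigr|\le4\pi K\theta^L\Delta\,\frac{M_w}M.
$$
Take the norm in $L^2(Q_u)$ and use \eqref{eq:align} for $x$ and for $y$. We find that the distance in $L^2(Q_u)$ from $\ex(\psi)$ to the constants is at most
$$
10\sqrt\eta+8\pi K\theta^L\Delta\le10\sqrt\eta+2\sqrt\kappa\,\Delta.
$$
On the other hand, $\osc\psi\le K\Delta\le1/2$, and $|\ex(a)-\ex(b)|\ge4|a-b|$ when $|a-b|\le1/2$. So this distance is at least $4(\Var_{Q_u}\psi)^{1/2}\ge4\sqrt\kappa\,\Delta$. We conclude that $\Delta\le5\sqrt{\eta/\kappa}\le r$.
\end{proof}

\section{Proof of Theorem~\ref{th:decay}}

Fix $m$, $d$ and an integer $k\ge m+2$. Let $\mathcal C$ be the class of all self-affine systems of $m+1$ maps in $\R^d$ such that the eigenvalues of each $A_j$ have modulus at least $1/k$, and the eigenvalues of each $A_u$, with $u$ non-empty, have modulus at most $1-1/k$. We consider probability vectors with $\min p_j\ge1/k$. Every pair $(\Phi,\pb)$ meets these conditions for some $k$.

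Let $X=\mathcal C\times\R^d$. For $x=(\Phi,\xi)$ define, using the coding map and the matrices of $\Phi$,
$$
\phi_x=\langle\xi,\Pi\rangle,\qquad T_jx=(\Phi,A_j^\tr\xi),\qquad\dist(x,y)=\osc(\phi_x-\phi_y).
$$
Then $(\phi_x)_u-\phi_{T_ux}$ is constant, so every measure is compatible. The theorem is a consequence of the following covering estimate.

\begin{prop}\label{prop:cover}
For every $\beta>0$ there is $\gamma>0$ such that for all large $R$ the set
$$
X_R=\Bigl\{x\in X:\ \osc\phi_x\le R,\ \ \Bigl|\int\ex(\phi_x)\,d\PP\Bigr|\ge R^{-\gamma}\text{ for some $\pb$ with $\min p_j\ge1/k$}\Bigr\}
$$
can be covered by at most $R^\beta$ closed balls of radius $1$ in $X$.
\end{prop}

\begin{proof}[Derivation of Theorem~\ref{th:decay}]
For large $n$ fix such a cover of $X_{2^n}$. Let $Z_n\subset\C^{m+1}$ consist of the tuples $(z_0',\ldots,z_m')$ for which there is a center $(\Phi',\xi')$ of the cover such that each $z_j'$ is an eigenvalue of $A_j'$. Then $|Z_n|\le d^{m+1}2^{\beta n}$. Let $\Ek(d,k,\beta)$ be the set of points that lie within $2^{-n/(2d^2)}$ of $Z_n$ for infinitely many $n$. Its Hausdorff dimension is at most $2d^2\beta$. Hence
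$$
\Ek_m=\bigcup_{d,k}\ \bigcap_{i\ge1}\Ek(d,k,1/i)
$$
has dimension zero.

Let $\Phi\in\mathcal C$ be affinely irreducible, so that $\xi\mapsto\osc\langle\xi,\Pi\rangle$ is a norm on $\R^d$. Let $v$ and $z_j$ be as in the theorem, and fix $\beta$. Take a frequency $\xi$ far out in a sequence showing that $v$ is slow. Put $x=(\Phi,\xi)$ and define $n$ by $2^{n-1}<\osc\phi_x\le2^n$. Then $x\in X_{2^n}$, so $\dist(x,y)\le1$ for some center $y=(\Phi',\xi')$.

Let $P_j$ be the characteristic polynomial of $A_j'$; the absolute values of its coefficients sum to at most $2^d$. The operator $S_j:g\mapsto g_j$ does not increase oscillation, and $P_j(S_j)\phi_y$ is constant by the Cayley--Hamilton theorem. So $\osc P_j(S_j)\phi_x\le2^d$, which means that
$$
|P_j(A_j^\tr)\xi|=O_\Phi(1).
$$
The component of $\xi$ in the generalized $z_j$-eigenspace of $A_j^\tr$ has length at least $c2^n$, where $c=c(\Phi,v)>0$. On that space $P_j(A_j^\tr)$ has norm $O_\Phi(1)$ and the single eigenvalue $P_j(z_j)$. Its smallest singular value is $O(2^{-n})$, so its determinant is $O(2^{-n})$, and $|P_j(z_j)|=O(2^{-n/d})$. Hence $z_j$ is within $O(2^{-n/d^2})$ of a root of $P_j$. This holds for all $j$ with the same center, and for arbitrarily large $n$. Thus $(z_0,\ldots,z_m)\in\Ek(d,k,\beta)$ for every $\beta$.
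\end{proof}

To prove Proposition~\ref{prop:cover} we check the hypotheses of Proposition~\ref{prop:count} uniformly in the system.

\begin{lemma}\label{lem:family}
There are $K,\theta,\kappa$, depending only on $m,d,k$, such that $X$ is a $(K,\theta)$-family, every word is $\kappa$-regular for $\PP$, and $|\phi_x|_\theta\le2\osc\phi_x$ for all $x$.
\end{lemma}

\begin{proof}
Fix $\Phi,\Phi'\in\mathcal C$. Let $V$ be the space of functions $\phi_{(\Phi,\xi)}-\phi_{(\Phi',\xi')}$ modulo constants, with the norm $\osc$. Its dimension is at most $2d$. The operators $S_u:\psi\mapsto\psi_u$ act on $V$ with norm at most $1$. Each is a quotient of $A_u^\tr\oplus(A'_u)^\tr$, so its eigenvalues are among those of $A_u$ and $A'_u$.

If an operator on $V$ has norm at most $2$ and all its eigenvalues have modulus at least $1/k$, then by the Cayley--Hamilton theorem its inverse has norm at most $K_0=(4k)^{2d}$. This applies to $S_j$, which gives (F2). It also applies to ${\rm Id}-S_w$ for every non-empty word $w$, so
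\begin{equation}\label{eq:sep}
\osc(\psi_u-\psi_{uw})\ge K_0^{-1}\osc\psi_u,\qquad\psi\in V.
\end{equation}
Suppose that $\osc\psi=1$ and $\osc\psi_w>1/2$. By \eqref{eq:sep}, the vectors $\psi_u$, where $u$ runs over the prefixes of $w$, are $(2K_0)^{-1}$-separated points of the unit ball of $V$. Comparing volumes gives $|w|<l:=(1+4K_0)^{2d}$. So $\|S_w\|\le1/2$ when $|w|=l$, and with $\theta=2^{-1/l}$ we get $|\psi|_\theta\le2\osc\psi$. This is (F3); taking $\xi'=0$ gives the last claim of the lemma.

On each cylinder of length $2l$ the function $\psi$ oscillates by at most $\frac14\osc\psi$. Hence there are two such cylinders on which its values differ everywhere by at least $\frac12\osc\psi$. Two consequences follow. First, $\Var_\PP\psi\ge\frac14k^{-4l}(\osc\psi)^2$; since $\PP_u=\PP$, every word is $\kappa$-regular with $\kappa=\frac14k^{-4l}$. Second, choose one point in each cylinder of length $2l$. Restricting $\phi_x$ to these points, modulo constants, maps $X$ into a normed space of dimension at most $(m+1)^{2l}$ and changes distances by a factor of at most $2$. This gives (F1).
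\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cover}]
Apply Proposition~\ref{prop:count} with $\frac14\beta\log(1/\theta)$ in place of $\beta$, with $Q=\PP$ and $G=\Om$. Let $N$ be minimal with $4\theta^{NL}R\le1$. By Lemma~\ref{lem:family}, condition (i) holds, and (ii) holds for any set of points with $\osc\phi_x\le R$. For large $R$ we have $NL\log(1/\theta)\le2\log R$. Moreover $e^{-\eps N}\le R^{-\gamma_0}$, where $\gamma_0=\eps/(L\log(1/\theta))$. Passing to a maximal $1$-separated subset, we see that for each fixed $\pb$ the set
$$
\Bigl\{x:\ \osc\phi_x\le R,\ \Bigl|\int\ex(\phi_x)\,d\PP\Bigr|\ge R^{-\gamma_0}\Bigr\}
$$
is covered by $R^{\beta/2}$ balls of radius $1$.

It remains to let $\pb$ vary. Fix a positive $\gamma<\min\{\gamma_0,1/2,\beta/(4m)\}$. If $\osc\phi_x\le R$, then $\phi_x$ oscillates by at most $1/R$ on cylinders of length $2NL$. So changing $\pb$ by $R^{-2\gamma}$ changes the integral by $O(R^{-2\gamma}\log R+1/R)$, which is less than $R^{-\gamma}/2$ for large $R$. Hence $X_R$ lies in the union of the sets above as $\pb$ runs over an $R^{-2\gamma}$-net. Such a net has $O(R^{2\gamma m})=o(R^{\beta/2})$ elements.
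\end{proof}

\section{Proof of Theorem~\ref{th:ac}}

\subsection{Reduction}
Write $A_j(t)=r_j(t)\Ok_j(t)$ and $\Pi_t(u\om)=A_u(t)\Pi_t(\om)+b_u(t)$. Primes now denote derivatives in $t$. Near any point of $\Ik$ the family extends holomorphically to a disc on which $\|A_j(t)\|\le\theta<1$. So $\Pi_t(\om)$ is holomorphic there, and each of its derivatives is locally bounded, uniformly in $\om$. Self-similar measures are exact dimensional \cite{FH}: $\log\mu_t(B(x,\varrho))/\log\varrho\to\dim\mu_t$ as $\varrho\to0$, for $\mu_t$-almost every $x$.

Fix $t$ for the moment and drop it from the notation. Let $\PP^x$ be the conditional measures of $\PP$ given $\Pi=x$. Once $\om|n$ is known, $\Pi(\om)$ and $\Pi(\sigma^n\om)$ determine each other, and $\om|n$ is independent of $\sigma^n\om$. Hence
\begin{equation}\label{eq:fiber}
(\PP^{\Pi(\om)})_{\om|n}=\PP^{\Pi(\sigma^n\om)}\quad\text{for almost every $\om$ and all $n$.}
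\end{equation}
We also have
\begin{equation}\label{eq:der}
\Pi'(u\om)=A_u\Pi'(\om)+A'_u\Pi(\om)+b'_u,
\end{equation}
where the last two terms are constant on each fiber of $\Pi$. Let $\Gamma(\om)$ be the covariance matrix of $\Pi'$ under $\PP^{\Pi(\om)}$. We call $t$ {\em non-degenerate} if $\Gamma(\om)$ is almost surely positive definite.

Let $\An(R)=\{\xi\in\R^d:R\le|\xi|\le4R\}$. We say that a measure $\mu$ has {\em property ${\bf P}(q)$} if there are finite measures $\nu_n$ such that
$$
\sum_n\|\mu-\nu_n\|<\infty\qquad\text{and}\qquad\int_{\An(2^n)}|\wh\nu_n|^2\,d\xi=O(2^{n(d-q)}),
$$
where $\|\cdot\|$ is the total variation. The theorem follows from the next two propositions and a simple lemma.

\begin{prop}\label{prop:nondeg}
Among the $t$ for which $\Phi_t$ is linearly irreducible and $h>d\chi(t)$, all but countably many are non-degenerate.
\end{prop}

\begin{prop}\label{prop:gain}
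Let $t_0$ be non-degenerate and $\beta\in(0,1/5)$. There are $q>\dim\mu_{t_0}$ and an open interval $U\ni t_0$ such that $\mu_t$ has property ${\bf P}(q)$ for all $t\in U$ outside a set of Hausdorff dimension at most $5\beta$.
\end{prop}

\begin{lemma}\label{lem:Pq}
Suppose that $\mu=\mu_t$ has property ${\bf P}(q)$. If $q>d$, then $\mu$ is absolutely continuous. If $q\le d$, then $\dim\mu\ge q$.
\end{lemma}

\begin{proof}
Take a smooth partition of unity $1=\sum_{n\ge0}\wh\psi_n$, where $\wh\psi_0$ has compact support and the $\wh\psi_n$, $n\ge1$, are dilates of one function and are supported in $\An(2^n)$. Then $g=\psi_0*\mu+\sum_{n\ge1}\psi_n*(\mu-\nu_n)$ is in $L^1$, and $\nu=\mu-g\,dx$ has Fourier transform $\sum_{n\ge1}\wh\psi_n\wh\nu_n$. If $q>d$, then $\nu\in L^2$ and we are done.

Let $q\le d$, and suppose that $\dim\mu<\alpha<q'<q$. Let $k_\varrho$ be a standard mollifier supported in $B(0,\varrho)$. Then $\|\nu*k_\varrho\|_2^2=O(\varrho^{q'-d})$. By exact dimensionality there are sets of $\mu$-measure tending to $1$ whose $\varrho$-neighborhoods $V_\varrho$ have volume $O(\varrho^{d-\alpha})$. But then
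$$
1-o(1)\le\int_{V_\varrho}\mu*k_\varrho\le\int_{V_\varrho}|g*k_\varrho|+O\bigl(\varrho^{(d-\alpha)/2}\varrho^{(q'-d)/2}\bigr)=o(1),
$$
a contradiction.
\end{proof}

\begin{proof}[Derivation of Theorem~\ref{th:ac}]
Fix $\beta$. To each non-degenerate $t_0$ attach $U(t_0)$ and $q(t_0)$ from Proposition~\ref{prop:gain}. Decreasing $q(t_0)$ slightly, we may assume that it is rational. For rational $q$, the set $S_q=\{t_0:q(t_0)=q\}$ is covered by countably many of the intervals $U(t_0)$ with $t_0\in S_q$. So $\mu_t$ has property ${\bf P}(q)$ for all $t\in S_q$ outside a set of dimension at most $5\beta$. For such $t$ we have $\dim\mu_t<q$ by the definition of $S_q$. Lemma~\ref{lem:Pq} then forces $q>d$, and $\mu_t$ is absolutely continuous.

As $\beta$ is arbitrary, the non-degenerate $t$ for which $\mu_t$ is not absolutely continuous form a set of dimension zero. Together with Proposition~\ref{prop:nondeg}, this proves the first claim. For the second, $\dim\mu_t=I(\om_1;\Pi_t)/\chi(t)\le h/\chi(t)$ by \cite{FH}; see also Lemma~\ref{lem:ent} below.
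\end{proof}

\subsection{Proof of Proposition~\ref{prop:nondeg}}\label{sec:nondeg}
Consider the jets $J^k_t=(\Pi_t,\Pi_t',\ldots,\Pi_t^{(k)})$, and put $h_k(t)=I(\om_1;J_t^k)$. For a random vector $Z$, let $H_\varrho(Z)$ be the entropy of $\lfloor Z/\varrho\rfloor$, and let $H_\varrho(Z\,|\,Y)$ be its conditional entropy given $Y$. ``Function of'' always means almost surely. The following is a case of the projection entropy formulas of \cite{FH,Feng}; we include a proof.

\begin{lemma}\label{lem:ent}
Fix $t$ and $k$. As $\varrho\to0$,
$$
\frac{H_\varrho(J^k)}{\log(1/\varrho)}\to\frac{h_k}\chi,\qquad\frac{H_\varrho(J^k\,|\,\Pi)}{\log(1/\varrho)}\to\frac{h_k-h_0}\chi.
$$
Moreover, $h_k=h_0$ if and only if $J^k$ is a function of $\Pi$.
\end{lemma}

\begin{proof}
Write $J=J^k$. By the Leibniz rule, $J(u\om)$ is an affine function of $J(\om)$ whose linear part $B_u=B_{u_1}\cdots B_{u_n}$ is block triangular and satisfies $\|B_u^{\pm1}\|=O(n^k\|A_u\|^{\pm1})$. By the law of large numbers, all singular values of $B_{\om|n}$ are $e^{-n\chi+o(n)}$, almost surely.

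Let $Y$ be either a constant or $\Pi$. Let $Z$ be uniform on the unit cube and independent of $\om$. For an invertible matrix $S$ put
$$
g(S)=I(\om;SJ+Z\,|\,Y),\qquad\iota(S)=I(\om_1;SJ+Z\,|\,Y).
$$
Here $g(S)$ is the conditional differential entropy of $SJ+Z$, so $g(S)=H_1(SJ\,|\,Y)+O(1)$. In particular $g(S)=O(1+\log^+\|S\|)$. The chain rule gives $g(S)=\iota(S)+\sum_jp_jg(SB_j)$. Iterating,
$$
g(S)=\sum_{i=0}^{n-1}\EE\,\iota(SB_{\om|i})+\EE\,g(SB_{\om|n}).
$$
We have $0\le\iota(S)\le I(\om_1;J\,|\,Y)$. By lower semicontinuity of mutual information, applied to $\om_1$ and $(J+S^{-1}Z,Y)$, the upper bound is approached as $\|S^{-1}\|\to0$. Take $S=\varrho^{-1}{\rm Id}$ and $n=\lfloor\chi^{-1}\log(1/\varrho)\rfloor$. The sum is then $nI(\om_1;J\,|\,Y)+o(n)$, and the last term is $o(n)$. This proves both limits.

The chain rule also gives $I(\om|n;J\,|\,\Pi)=n(h_k-h_0)$. If this vanishes for all $n$, then $\om$ and $J$ are conditionally independent given $\Pi$, so $J$ is a function of $\Pi$. The converse is clear.
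\end{proof}

\begin{lemma}\label{lem:dich}
If $\Phi_t$ is linearly irreducible, then either $t$ is non-degenerate or $\Pi'_t$ is a function of $\Pi_t$.
\end{lemma}

\begin{proof}
By \eqref{eq:fiber} and \eqref{eq:der}, $\Ok_{\om_1}^\tr\ker\Gamma(\om)\subset\ker\Gamma(\sigma\om)$ almost surely. The two dimensions have the same distribution, so equality holds. Thus the orthogonal projection $\pi(\om)$ onto $\ker\Gamma(\om)$ satisfies $\pi(\om)=\Ok_{\om|n}\pi(\sigma^n\om)\Ok_{\om|n}^\tr$. Its conditional expectation given $\om|n$ is $\Ok_{\om|n}(\EE\pi)\Ok_{\om|n}^\tr$, which has the same Hilbert--Schmidt norm as $\EE\pi$. By martingale convergence $\EE\|\pi\|_{\rm HS}^2=\|\EE\pi\|_{\rm HS}^2$, so $\pi$ is almost surely constant. It commutes with every $\Ok_j$, and so it is $0$ or the identity.
\end{proof}

Suppose now that Proposition~\ref{prop:nondeg} fails, and let $S$ be the uncountable set of counterexamples. Let $t\in S$. Lemma~\ref{lem:ent} gives $h_0(t)\le d\chi(t)<h$, so $\Pi_\bullet$ is not a function of $\Pi_t$. An analytic function is determined by its derivatives at $t$. Hence there is a least $k$ such that $J_t^k$ is not a function of $\Pi_t$. By Lemma~\ref{lem:dich}, $k\ge2$ and $h_1(t)=h_0(t)$.

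Replace $S$ by an uncountable subset on which $k$ is constant and $(h_k(t)-h_0(t))/\chi(t)\ge c$ for some $c>0$. By Lemma~\ref{lem:ent} with the first jet, a further uncountable subset and some $\varrho_0>0$ satisfy
\begin{equation}\label{eq:small}
H_\varrho(J^1_t)-H_\varrho(\Pi_t)\le\frac c{2k}\log(1/\varrho)\qquad\text{for all }\varrho<\varrho_0,\ t\in S.
\end{equation}
Fix $t\in S$ which is an accumulation point of $S$. Let $t+\delta\in S$, with $\delta\neq0$ small, and put $\varrho=|\delta|^k$. Since $J_t^{k-1}$ is a function of $\Pi_t$, Taylor's formula gives functions $g_0,g_1$ of $\Pi_t$ such that
$$
\Pi_{t+\delta}=g_0+O(\varrho),\qquad\Pi'_{t+\delta}=g_1+\frac{\delta^{k-1}}{(k-1)!}\Pi^{(k)}_t+O(\varrho).
$$
Given $\Pi_t$, the vector $\lfloor\Pi_{t+\delta}/\varrho\rfloor$ takes $O(1)$ values. Therefore
\begin{align*}
H_\varrho(J^1_{t+\delta})-H_\varrho(\Pi_{t+\delta})&\ge H_\varrho(\Pi'_{t+\delta}\,|\,\Pi_t)-O(1)\\
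&\ge H_{|\delta|}(J_t^k\,|\,\Pi_t)-O(1)\ \ge\ (c-o(1))\log(1/|\delta|)
\end{align*}
as $\delta\to0$. By \eqref{eq:small}, the left-hand side is at most $\frac c2\log(1/|\delta|)$. This contradiction proves the proposition. \qed

\subsection{Beginning of the proof of Proposition~\ref{prop:gain}}\label{sec:block}
From now on $t_0$ and $\beta$ are fixed. We write $\Pi,\Pi',\mu$ for the objects at $t_0$, and $s=\dim\mu$. Let $\varrho>0$ be small and $\ell=\log(1/\varrho)$. Constants $C$ do not depend on $\varrho$ or on the frequency.

For $c\in(0,1)$ define a norm on functions of $(\tau,\eta)\in\R\times\R^d$ by
$$
\|\Psi\|_*^2=\Bigl(\int_{|\tau|\le1/\varrho}\Bigl(\int_{|\eta|\le1/\varrho}|\Psi(\tau,\eta)|^2\,d\eta\Bigr)^{1/c}d\tau\Bigr)^{c}.
$$
For a Borel set $G\subset\Om$, let $D(G)$ be the least constant such that
\begin{equation}\label{eq:D}
\Bigl\|\int_Gg\,\ex\bigl(\langle\eta,\Pi\rangle+\tau\langle v,\Pi'\rangle\bigr)\,d\PP\Bigr\|_*^2\le D(G)\,\|g\|^2_{L^2(\PP)}
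\end{equation}
for all $g$ and all $v\in\An(1)$. Trivially, $D(\Om)\le C\varrho^{-d-c}$.

\begin{lemma}\label{lem:block}
There are $c\in(0,1)$ and Borel sets $G_\varrho$ with $\PP(G_\varrho)\to1$ such that $D(G_\varrho)\le\varrho^{s-d-2\beta c}$ for all small $\varrho$.
\end{lemma}

\begin{proof}
We apply Proposition~\ref{prop:count} on the fibers. Let $X=\R^d$, $T_j\xi=A_j(t_0)^\tr\xi$ and $\phi_\xi=\langle\xi,\Pi'\rangle$. This is a $(K,\theta)$-family for some $K$, where (F3) follows from Cauchy's estimate. By \eqref{eq:der}, almost every $\PP^x$ is compatible with it. Take $\delta$ from Proposition~\ref{prop:count}, with $\frac13\beta\log(1/\theta)$ in place of $\beta$. By non-degeneracy there is $\kappa>0$ such that $\PP(\Gamma\ge\kappa\,{\rm Id})>1-\delta/2$. This determines $L$ and $\eps$. Let $N$ be minimal with $\theta^{NL}\le\varrho^2$. Then $NL\log(1/\theta)\le3\ell$ for small $\varrho$, and $e^{-\eps N}\le\varrho^c$ for some fixed $c\in(0,1)$.

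Let $G=G_\varrho$ be the set of $\om$ which satisfy \eqref{eq:fiber} and the following two conditions:
\begin{itemize}
\item $\Gamma(\sigma^{nL}\om)\ge\kappa\,{\rm Id}$ for all but at most $\delta N$ of the $n\in\{0,\ldots,N-1\}$;
\item $\mu(B(\Pi(\om),\varrho))\le\varrho^{s-\beta c/2}$.
\end{itemize}
By the ergodic theorem and exact dimensionality, $\PP(G_\varrho)\to1$. By \eqref{eq:fiber}, condition (i) of Proposition~\ref{prop:count} holds for $Q=\PP^x$ and the set $G\cap\Pi^{-1}(x)$. So for $\mu$-almost every $x$, every $1$-separated set of diameter at most $\varrho^{-2}$ contains at most $\varrho^{-\beta}$ points $\xi$ with
$$
\Bigl|\int_G\ex(\langle\xi,\Pi'\rangle)\,d\PP^x\Bigr|\ge\varrho^c.
$$

Fix $v\in\An(1)$, and let $\mathcal T\subset[-1/\varrho,1/\varrho]$ be a $1$-separated set of $n\le3/\varrho$ points. Consider the Gram matrix in $L^2(\PP^x)$ of the functions $1_G\,\ex(\tau\langle v,\Pi'\rangle)$, $\tau\in\mathcal T$. Its entries have modulus at most $1$, and at most $\varrho^{-\beta}$ entries in each row exceed $\varrho^c$ in modulus. So its norm is at most
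$$
\min\{n,\varrho^{-\beta}\}+n\varrho^c\le4n^{1-c}\varrho^{-\beta c}.
$$
Let $\|g\|_{L^2(\PP)}=1$, and put $g_\tau(x)=\int_Gg\,\ex(\tau\langle v,\Pi'\rangle)\,d\PP^x$. Integrating the resulting bound over $x$, we obtain
\begin{equation}\label{eq:sieve}
\sum_{\tau\in\mathcal T}\|g_\tau\|^2_{L^2(\mu)}\le4n^{1-c}\varrho^{-\beta c}.
\end{equation}

The integral in \eqref{eq:D} equals $\wh{g_\tau\mu}(\eta)$. Majorize the indicator of the unit ball by a non-negative function whose Fourier transform is bounded and supported in the unit ball. This gives
$$
a(\tau):=\int_{|\eta|\le1/\varrho}|\wh{g_\tau\mu}|^2d\eta\le C\varrho^{-d}\int|g_\tau(x)|^2\mu(B(x,\varrho))\,d\mu(x)\le C\varrho^{s-d-\beta c/2}\|g_\tau\|_{L^2(\mu)}^2.
$$
By \eqref{eq:sieve}, the $n$-th largest value of $a$ on $(\tau_0+\Z)\cap[-1/\varrho,1/\varrho]$ is at most $C\varrho^{s-d-3\beta c/2}n^{-c}$. Raise this to the power $1/c$, sum over $n\le3/\varrho$, and integrate over $\tau_0\in[0,1)$. We get $D(G)\le C\ell^c\varrho^{s-d-3\beta c/2}$, which proves the lemma.
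\end{proof}

\subsection{Passing from one scale to the next}\label{sec:rec}
Fix $c$ as in Lemma~\ref{lem:block}, and let $U=(t_0-\varrho^2,t_0+\varrho^2)$. For a Borel set $B\subset\Om$, the function
$$
F_B(t,\xi)=\int_B\ex(\langle\xi,\Pi_t\rangle)\,d\PP
$$
is holomorphic for $t$ near $t_0$ and $\xi\in\C^d$, where $\langle\cdot,\cdot\rangle$ is extended bilinearly. For real $t$ and $\xi$ with $|t-t_0|\le2\varrho^2$ and $|\xi|\ge1/\varrho$, define
$$
F_B^*(t,\xi)=\sup\bigl\{|F_B(\tilde t,\tilde\xi)|:\ \tilde t\in\C,\ \tilde\xi\in\C^d,\ |\tilde t-t|\le1/|\xi|,\ |\tilde\xi-\xi|\le1\bigr\}.
$$
The phase has bounded imaginary part on this set, so $F^*_B\le C$. For $R\ge1/\varrho$ put
$$
E_R(B,t)=\int_{\An(R)}F_B^*(t,\xi)^2\,d\xi,\qquad\Nk_R(B)=\|E_R(B,\cdot)\|_{L^{1/c}(U)}.
$$
Then $\Nk_R(B)\le CR^d$.

Let $W$ be the set of minimal words $w$ with $\|A_w(t_0)\|\le\varrho$. Their cylinders partition $\Om$, and $|w|\le C\ell$. For $w\in W$, $\om\in[w]$ and complex $t$ with $|t-t_0|\le2\varrho^2$, we have
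\begin{equation}\label{eq:approx}
\|A_w(t)\|+|b_w(t)-\Pi(\om)|\le C\varrho,\qquad\|A'_w(t)\|+|b'_w(t)-\Pi'(\om)|\le C\varrho\ell.
\end{equation}
For real $t$ in this range, $A_w(t)$ is a similitude with ratio between $\varrho/C$ and $C\varrho$. For $W'\subset W$ let $W'B=\{w\om:w\in W',\ \om\in B\}$. Then
\begin{equation}\label{eq:selfsim}
F_{W'B}(t,\xi)=\sum_{w\in W'}p_w\,\ex(\langle\xi,b_w(t)\rangle)\,F_B(t,A_w(t)^\tr\xi).
\end{equation}

\begin{lemma}\label{lem:rec}
There is $C_0\ge1$ such that the following holds for small $\varrho$. Suppose that $\PP(G\cap[w])\ge p_w/2$ for all $w\in W'$. Then for all $B$ and all $R\ge\varrho^{-3}$,
$$
\Nk_R(W'B)\le C\ell^{2d+2}\varrho^cD(G)\,\sup\{\Nk_{R'}(B):\ \varrho R/C_0\le R'\le C_0\varrho R\}.
$$
\end{lemma}

\begin{proof}
Put $\Lambda=1/(\varrho\ell^2)$. Fix $t_1\in U$ and $\xi_1\in\An(R)$, and let
$$
v=\xi_1/R,\qquad m_w=F_B^*(t_1,A_w(t_1)^\tr\xi_1).
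$$
We use local coordinates
$$
t=t_1+(\tau+\tilde\tau)/R,\qquad\xi=\xi_1+\eta+\tilde\eta,
$$
where $z=(\tau/\Lambda,\eta/\Lambda,\tilde\tau,\tilde\eta)$ ranges over the polydisc of radius $2$ in $\C^{2d+2}$. There $|t-t_1|\le4\Lambda/R\le\varrho^2$. By \eqref{eq:approx}, for small $\varrho$,
$$
|A_w(t)^\tr\xi-A_w(t_1)^\tr\xi_1|\le C\varrho\ell\Lambda\le1,\qquad|t-t_1|\cdot|A_w(t_1)^\tr\xi_1|\le C\varrho\Lambda\le1.
$$
So $|F_B(t,A_w(t)^\tr\xi)|\le m_w$ on the polydisc. Again by \eqref{eq:approx}, for $\om\in[w]$,
$$
\langle\xi,b_w(t)\rangle=\langle\xi_1,b_w(t_1)\rangle+\langle\eta,\Pi(\om)\rangle+\tau\langle v,\Pi'(\om)\rangle+O(1),
$$
and the first term on the right is real. Hence \eqref{eq:selfsim} can be written as
$$
F_{W'B}(t,\xi)=\int_G\Psi_\om(z)\,\ex\bigl(\langle\eta,\Pi(\om)\rangle+\tau\langle v,\Pi'(\om)\rangle\bigr)\,d\PP(\om).
$$
Here $\Psi_\om=0$ for $\om\notin W'\Om$, while for $\om\in[w]$, $w\in W'$,
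$$
\Psi_\om(z)=\frac{p_w}{\PP(G\cap[w])}\,\ex\bigl(\langle\xi,b_w(t)\rangle-\langle\eta,\Pi(\om)\rangle-\tau\langle v,\Pi'(\om)\rangle\bigr)F_B(t,A_w(t)^\tr\xi).
$$
This function is holomorphic and bounded by $Cm_w$. So $\Psi_\om(z)=\sum_\alpha g_\alpha(\om)z^\alpha$, with $|g_\alpha|\le C2^{-|\alpha|}m_w$ on $[w]$.

Now let $\tau,\eta$ be real, with $|\tau|,|\eta|\le\Lambda$ and $\xi_1+\eta\in\An(R)$. The supremum defining $F^*_{W'B}(t_1+\tau/R,\xi_1+\eta)$ involves only $|\tilde\tau|,|\tilde\eta|\le1$, where $|z^\alpha|\le1$. Therefore
$$
F^*_{W'B}(t_1+\tau/R,\xi_1+\eta)\le\sum_\alpha\Bigl|\int_Gg_\alpha\,\ex\bigl(\langle\eta,\Pi\rangle+\tau\langle v,\Pi'\rangle\bigr)\,d\PP\Bigr|.
$$
The triangle inequality for $\|\cdot\|_*$ and \eqref{eq:D} yield
$$
\Bigl\|\int_{|\eta|\le\Lambda,\ \xi_1+\eta\in\An(R)}F^*_{W'B}(t_1+\tau/R,\xi_1+\eta)^2\,d\eta\Bigr\|_{L^{1/c}(|\tau|\le\Lambda)}\le CD(G)\sum_{w\in W'}p_wm_w^2.
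$$

Integrate this over $\xi_1\in\An(R)$. On the left we use Minkowski's inequality, and the fact that each point of $\An(R)$ is within $\Lambda$ of a set of $\xi_1\in\An(R)$ of volume at least $\Lambda^d/C$. On the right we substitute $A_w(t_1)^\tr\xi_1$ for $\xi_1$. The images of $\An(R)$ are covered by $O(1)$ annuli $\An(R')$, chosen independently of $w$ and $t_1$, with $\varrho R/C_0\le R'\le C_0\varrho R$. We obtain
$$
\Lambda^d\,\bigl\|E_R(W'B,t_1+\tau/R)\bigr\|_{L^{1/c}(|\tau|\le\Lambda)}\le CD(G)\,\varrho^{-d}\sum_{R'}E_{R'}(B,t_1).
$$
Finally take the $L^{1/c}$ norm in $t_1\in U$. For each $t\in U$, the $\tau\in[-\Lambda,\Lambda]$ with $t-\tau/R\in U$ have measure at least $\Lambda$. So the left-hand side becomes at least $\Lambda^{d+c}\Nk_R(W'B)$. Since $\Lambda^{-d-c}\varrho^{-d}\le\ell^{2d+2}\varrho^c$, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof}
Let $W_{\rm g}$ be the set of $w\in W$ with $\PP(G_\varrho\cap[w])\ge p_w/2$, and let $W_{\rm b}=W\setminus W_{\rm g}$. Then $\PP(W_{\rm b}\Om)\le2\PP(\Om\setminus G_\varrho)\to0$ as $\varrho\to0$. Put
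$$
a=d-s-c(1-2\beta),\qquad\alpha=\frac{\beta c}{d+1},
$$
and note that $-1\le a\le d$. By Lemma~\ref{lem:block}, the factor in Lemma~\ref{lem:rec} for $W'=W_{\rm g}$ and $G=G_\varrho$ is at most $C\ell^{2d+2}\varrho^{-a}$. For $W'=W_{\rm b}$ and $G=\Om$ it is at most $C\ell^{2d+2}\varrho^{-d}$, which is at most $\varrho^{-d-1}$ times the previous bound.

Given a large $R$, let $M$ be maximal with $(\varrho/C_0)^MR\ge\varrho^{-3}$. Then
$$
1\le\varrho^MR\le C_0^{M+1}\varrho^{-4}.
$$
The $2^M$ sets $W_1W_2\cdots W_M\Om$, with $W_i\in\{W_{\rm g},W_{\rm b}\}$, partition $\Om$. Let $B_R$ be the union of those in which $W_{\rm b}$ occurs at most $\alpha M$ times. If $\varrho$ is so small that $\PP(W_{\rm b}\Om)^\alpha\le1/4$, then
\begin{equation}\label{eq:mass}
\PP(\Om\setminus B_R)\le2^M\,\PP(W_{\rm b}\Om)^{\alpha M}\le2^{-M}.
\end{equation}

Apply Lemma~\ref{lem:rec} $M$ times to each of the sets making up $B_R$. All frequencies that occur are at least $\varrho^{-3}$. The last one is at most $C_0^{2M+1}\varrho^{-4}$, and there we use $\Nk_{R'}(\Om)\le C(R')^d$. Since $\Nk_R^{1/2}$ is subadditive on disjoint sets, adding up costs a factor $4^M$. Also $\varrho^{-aM}\le O_\varrho(C^M)R^a$. Altogether,
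$$
\Nk_R(B_R)\le O_\varrho(1)\,(C\ell^{2d+2})^M\,R^a\,\varrho^{-(d+1)\alpha M}.
$$
We now fix $\varrho$, so small that in addition $C\ell^{2d+2}\le\varrho^{-\beta c}$. As $\varrho^{-M}\le R$, we get
$$
\Nk_R(B_R)=O(R^{a+2\beta c}).
$$
Put $q=s+\beta c$. By Chebyshev's inequality, the set of $t\in U$ with $E_R(B_R,t)>R^{d-q}$ has Lebesgue measure $O(R^{-1+5\beta})$.

Let $U_R$ be the set of $t\in U$ with $\int_{\An(R)}|F_{B_R}(t,\xi)|^2d\xi>R^{d-q}$. By the definition of $F^*$, the inequality $E_R(B_R,\cdot)>R^{d-q}$ holds at all points of $U$ within $1/(4R)$ of $U_R$. Hence $U_R$ can be covered by $O(R^{5\beta})$ intervals of length $1/R$, and
$$
\Dh\Bigl(\limsup_{n\to\infty}U_{2^n}\Bigr)\le5\beta.
$$
For $t\in U$ outside this set, let $\nu_n$ be the image under $\Pi_t$ of the restriction of $\PP$ to $B_{2^n}$. Then $\wh\nu_n=F_{B_{2^n}}(t,\cdot)$. By \eqref{eq:mass}, $\sum_n\|\mu_t-\nu_n\|<\infty$, because $M$ grows linearly in $n$. So $\mu_t$ has property ${\bf P}(q)$. This proves Proposition~\ref{prop:gain}, and with it Theorem~\ref{th:ac}. \qed

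\end{document}
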